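\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\vp}{\varepsilon}
\newcommand{\C}{\mathscr{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Classification and embedding theorems for non-nuclear $C^*$-algebras with the Weak Expectation Property and the Local Lifting Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Kirchberg's embedding theorem and the Kirchberg--Phillips classification to a class of simple $C^*$-algebras that are not nuclear. We consider the separable unital $C^*$-algebras $A\ne\CC$ with the WEP and the LLP on which every unital completely positive map is approximately inner. The nuclear ones are the Kirchberg algebras. We show that the non-nuclear ones are also classified by $KK$-theory, and that each Kirchberg algebra has exactly one non-nuclear twin. A separable unital $C^*$-algebra embeds in such a twin if and only if its finite dimensional subspaces embed almost completely isometrically in $C^*(\F_\infty)$. In particular, a single separable $C^*$-algebra with the WEP and the LLP contains all separable $C^*$-algebras with the LLP. The proofs rest on a dichotomy: if a unital $C^*$-algebra $A$ with the LLP is not nuclear, then $A\ot\K$ has, up to arbitrarily small distortion, the same finite dimensional operator subspaces as $C^*(\F_\infty)$.
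\end{abstract}

\medskip MSC (2020): 46L06, 46L07, 46L35, 19K35
\medskip

Nuclearity has two important weakenings: Lance's Weak Expectation Property (WEP) and Kirchberg's Local Lifting Property (LLP). The model for the first is $B(\ell_2)$, and the model for the second is $\C=C^*(\F_\infty)$. Neither property implies the other \cite{JP,MIP}. Pisier \cite{Pi} showed that even together they do not imply nuclearity. His example is an inductive limit depending on infinitely many choices, and he arranged these so that it has the same finite dimensional operator subspaces as $\C$.

This raises three questions. How many such algebras are there? Is one of them canonical? What are their subalgebras? For nuclear algebras that are simple and purely infinite, the answers are the theorems of Kirchberg and Phillips \cite{KP,Ph}: these algebras are classified by $KK$-theory, the Cuntz algebra $\OO_2$ is the canonical one, and its subalgebras are the separable exact $C^*$-algebras. Without nuclearity, classification by $K$-theory is known to fail in general (see e.g.\ \cite{Da} and \cite[\S4.3]{Ph}).

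We answer the three questions in the non-nuclear case. Call a unital $C^*$-algebra $A\neq\CC$ \emph{cp-inner} if every unital completely positive map $A\to A$ is a pointwise limit of maps $x\mapsto s^*xs$, with $s\in A$ an isometry. For nuclear $A$ this says exactly that $A$ is simple and purely infinite \cite[\S1]{KP}. By a \emph{P-algebra} we mean a separable, non-nuclear, cp-inner $C^*$-algebra with the WEP and the LLP. Our main results are the following.

\begin{itemize}
\item Two P-algebras are isomorphic if and only if there is a $KK$-equivalence between them preserving the class of the unit (Theorem \ref{iso}).
\item Every separable unital $C^*$-algebra with the WEP and the LLP, and in particular every nuclear one, is equivalent in this sense to a P-algebra (Theorem \ref{range}). So the P-algebras satisfying the UCT are classified by $(K_0,[1],K_1)$, and all values occur.
\item A separable unital $C^*$-algebra embeds in a given P-algebra if and only if it locally embeds in $\C$ as an operator space. The embeddings are then governed by $KK$-theory (Theorem \ref{emb}).
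\end{itemize}

As far as we know, this is the first classification by $K$-theory of a class of simple non-nuclear $C^*$-algebras. The embedding theorem may be compared with the theorem of Junge and Pisier \cite{JP} that no separable $C^*$-algebra contains all the separable ones. One cannot weaken ``cp-inner'' to ``simple and purely infinite'' (Proposition \ref{nec}).

One would expect the local operator space structure to be a further invariant. The main point of the proof is that it is not. We show that $\C$ locally embeds in $A\ot\K$ for \emph{every} non-nuclear $A$ with the LLP (Theorem \ref{dich}). Thus the feature that was built into the example of \cite{Pi} is, after stabilization, unavoidable. It also follows that all non-nuclear algebras with the WEP and the LLP, simple or not, form nuclear pairs with the same algebras (Corollary \ref{same}).

The $KK$-theoretic part adapts the methods of Kirchberg and Phillips and their treatment by Gabe \cite{Ga1,Ga2}. The idea of replacing nuclear maps by another cone of completely positive maps is Kirchberg's. Canonical objects with the WEP and a lifting property were studied for operator spaces in \cite{PiG}. For recent work on the LLP and on local embeddings into $\C$, see \cite{FW,Io,PR,Roy}.

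\medskip
\noindent{\bf Some abbreviations.} We use f.d.\ for finite dimensional, s.a.\ for self-adjoint and c.p.\ for completely positive; u.c.p.\ and c.c.p.\ mean unital c.p.\ and contractive c.p. Unless stated otherwise, $A$ and $B$ are separable unital $C^*$-algebras. Homomorphisms are $*$-preserving but need not be unital. A \emph{compression} of a map $\theta$ is a map $c^*\theta(\cdot)c$ with $\|c\|\le1$. We put $A_\infty=\ell_\infty(A)/c_0(A)$ and $\K=K(\ell_2)$. Our general references are \cite{BO,Ro}.

\section{Nuclear pairs}

A pair $(A,D)$ is \emph{nuclear} if $A\ot_{\min}D=A\ot_{\max}D$. By Kirchberg's theorems \cite{Kir}, $A$ has the WEP if and only if $(A,\C)$ is nuclear, and $A$ has the LLP if and only if $(A,B(\ell_2))$ is nuclear.

For fixed $D$, the nuclearity of $(A,D)$ passes to tensor products with nuclear algebras, to hereditary subalgebras, to split extensions and to closures of increasing unions. These facts are standard and hold without units. We need one more operation.

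Let $\mathcal E$ be a full, countably generated Hilbert $A$-module with a faithful unital left action of $A$. Its Toeplitz algebra $\mathcal T_{\mathcal E}$ acts on the Fock module $\bigoplus_{k\ge0}\mathcal E^{\ot k}$. It is generated by $A$ and by creation operators $T_\xi$, which satisfy $T_\xi^*xT_\eta=\langle\xi,x\eta\rangle$. The vacuum vector gives a conditional expectation onto $A$, and the inclusion $A\subset\mathcal T_{\mathcal E}$ is a $KK$-equivalence. See \cite{Pim} and \cite[\S4.6]{BO}.

\begin{lem}\label{toep}
If $(A,D)$ is nuclear, so is $(\mathcal T_{\mathcal E},D)$. In particular the WEP and the LLP pass from $A$ to $\mathcal T_{\mathcal E}$.
\end{lem}
\begin{proof}
The fixed point algebra $\mathcal F$ of the gauge action is the closure of an increasing union of algebras $\mathcal F_k$. Here $\mathcal F_0=A$, and $\mathcal F_k$ is a split extension of $\mathcal F_{k-1}$ by $K(\mathcal E^{\ot k})$, which is a hereditary subalgebra of $A\ot\K$. Hence $(\mathcal F,D)$ is nuclear. Averaging the gauge action gives a faithful expectation on $\mathcal T_{\mathcal E}\ot_{\max}D$ whose range is the closure of $\mathcal F\ot D$. The quotient map onto $\mathcal T_{\mathcal E}\ot_{\min}D$ is equivariant and is injective on this range. So it is injective.
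\end{proof}

\section{The WEP and the LLP}

We use the two properties in their original form. If $A\subset B(H)$ has the WEP, there is a u.c.p.\ map $P:B(H)\to A^{**}$ fixing $A$. If $B$ has the LLP, every c.c.p.\ map from $B$ to a quotient $C^*$-algebra has a c.c.p.\ lifting on each f.d.\ operator system, and the lifting can be taken unital if the map is.

As in \cite{Pi}, we say that $B$ \emph{locally embeds} in $D$ if for every f.d.\ $E\subset B$ and $\vp>0$ there is an injective $u:E\to D$ with $\|u\|_{cb}\|u^{-1}\|_{cb}\le1+\vp$. Here $u^{-1}$ is defined on $u(E)$. Every algebra with the LLP locally embeds in $\C$ (\cite{JP}, \cite[\S3]{Pi}). Applying this to $M_2(\C)$, we see that $M_2(B)$ locally embeds in $\C$ whenever $B$ does.

The results of this section are variants of facts from \cite{Kir}.

\begin{lem}\label{weak}
Let $B$ have the LLP, let $\Phi:B\to D^{**}$ be c.p.\ and let $S\subset B$ be a f.d.\ operator system. Then $\Phi_{|S}$ is a pointwise weak$^*$ limit of c.p.\ maps $S\to D$ of norm at most $\|\Phi\|$.
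\end{lem}
\begin{proof}
By Kaplansky's theorem, $D^{**}$ is a quotient of the $C^*$-algebra of bounded, strong$^*$ convergent nets in $D$ over a suitable directed set. Lift $\Phi_{|S}$ to that algebra and take coordinates.
\end{proof}

\begin{pro}\label{ext}
Assume that $A$ has the WEP and that $B$ locally embeds in $\C$. Let $S\subset B$ be a f.d.\ operator system, let $\delta>0$, and let $\phi:S\to A$ be unital and s.a.\ with $\|\phi\|_{cb}\le1+\delta$. Then there is a u.c.p.\ map $\psi:B\to A$ with $\|\psi_{|S}-\phi\|\le4\delta$.
\end{pro}
\begin{proof}
We claim that for every f.d.\ operator system $S'\supset S$ and every $\delta'>0$ there is a unital s.a.\ map $\phi':S'\to A$ with
$$\|\phi'\|_{cb}\le1+\delta'\quad\text{and}\quad\|\phi'_{|S}-\phi\|\le3\delta .$$
Granting this, apply it repeatedly along increasing operator systems with dense union, with numbers $\delta'$ of sum at most $\delta/3$. The maps converge pointwise to a unital complete contraction, which is the required $\psi$.

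To prove the claim, let $A\subset B(H)$. By the usual perturbation lemma \cite[Appendix B]{BO} and Arveson's theorem, there is a u.c.p.\ map $\Phi:B\to B(H)$ with $\|\Phi_{|S}-\phi\|\le2\delta$. Choose $j:S'\to\C$ with $\|j\|_{cb}\le1+\delta'/2$ and $\|j^{-1}\|_{cb}\le1$. By Paulsen's off-diagonal trick, $\Phi j^{-1}$ is the restriction of a corner of a u.c.p.\ map $M_2(\C)\to M_2(B(H))$. Compose the latter with $P$ and apply Lemma \ref{weak} to $M_2(\C)$. This gives maps $\phi_i:S'\to A$ with $\|\phi_i\|_{cb}\le1+\delta'/2$ that tend weak$^*$ to $P\Phi_{|S'}$.

Since $B(S,A)^{**}=B(S,A^{**})$ isometrically, $P\Phi_{|S}-\phi$ is a weak$^*$ limit of maps $\rho_i:S\to A$ of norm at most $2\delta$. We may use the same index set. Then $\phi_{i|S}-\phi-\rho_i$ and $\phi_i(1)-1$ tend weakly to $0$. After passing to convex combinations they tend to $0$ in norm. For $i$ large, take the s.a.\ part of $\phi_i$ and correct its value at $1$ by a small map of rank one. This gives $\phi'$.
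\end{proof}

Applying this to the Paulsen system of a complete contraction gives:

\begin{cor}\label{corner}
Let $A,B$ be as in Proposition \ref{ext} and let $E\subset B$ be f.d. Every complete contraction $E\to A$ is a norm limit of maps $x\mapsto\psi(x\ot e_{12})_{12}$ with $\psi:M_2(B)\to M_2(A)$ u.c.p.
\end{cor}

\section{Outline}

In the classical proofs, nuclearity and exactness serve to show that a nearly isometric map $B\to A$ can be compressed onto any other c.c.p.\ map. We call a sequence of maps with this property \emph{dominant}. In \S\ref{scone} and \S\ref{smain} we show that a single dominant sequence is all that the embedding and classification theorems require.

If $A$ is a P-algebra, then by Proposition \ref{ext} maps between f.d.\ pieces of $A$ nearly extend to $A$, and so they are nearly inner. A dominant sequence therefore exists as soon as $B$ locally embeds in $A$ (\S\ref{sinner}). What remains is to determine the local structure of $A$, and we begin with that in \S\ref{sloc}.

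There we must manufacture approximate copies of the generators of $\C$, knowing only that $A$ has the LLP and is not nuclear. Non-nuclearity provides $k$ unitaries with a spectral gap. The gap lets us correlate them with the free generators of $L(\F_k)$. The correlation $c$ is tiny, but it is much larger than $k^{-1/2}$. The LLP moves this correlation from $L(\F_k)$ to $C^*(\F_k)$, where finite quotients can detect it. Averaging many weakly correlated elements then gives, as in the law of large numbers, elements that are almost perfectly correlated.

\section{The local structure of algebras with the LLP}\label{sloc}

Let $g_1,\dots,g_k$ be the generators of $\F_k$, and let $\tau_0$ be the trace of $L(\F_k)$. We write $\widehat x(w)$ for the Fourier coefficient at $w\in\F_k$ of an element $x$ of $L(\F_k)$ or of $C^*(\F_k)$. The generators of $\C$ are denoted by $U_j$.

\begin{lem}\label{gap}
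Let $A$ be non-nuclear, $n\ge1$ and $\eta>0$. There are a von Neumann algebra $N$ with a faithful normal tracial state $\tau$, a multiple $k$ of $n$, and unitaries $u_1,\dots,u_k\in N$ such that:
\begin{itemize}
\item[\rm(i)] $R:=2\|\sum u_i\ot\overline{u_i}\|_{\min}\le\eta k$;
\item[\rm(ii)] for every $\vp>0$ there are $m$, contractions $a_i\in M_m(A)$ and a c.c.p.\ map $\Psi:M_m(A)\to N$ for which $\Psi(a_i)$, $\Psi(a_i^*a_{i'})$ and $\Psi(a_ia_{i'}^*)$ are within $\vp$ of $u_i$, $u_i^*u_{i'}$ and $u_iu_{i'}^*$ in $L_1(\tau)$.
\end{itemize}
\end{lem}
\begin{proof}
Some representation of $A$ on a separable space generates a non-injective von Neumann algebra $M$. By Takesaki duality there is a semifinite $M_0$ with an action $\alpha$ of $\mathbb R$ such that $M_0\rtimes\mathbb R\cong M\overline\ot B(\ell_2)$. Then $M_0$ is not injective, so some corner of $M_0$ of finite trace is not injective. By Haagerup's criterion \cite[Lemma 2.2]{Ha}, this corner has a non-zero direct summand $N=zM_0z$ containing unitaries $v_1,\dots,v_r$ with $\|\sum v_i\ot\overline{v_i}\|_{\min}<r$. List all the products of $L$ of these unitaries, each one $n$ times. For $L$ large this gives (i).

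Realize $M_0\rtimes\mathbb R$ inside $M_0\overline\ot B(L_2(\mathbb R))$. The slice map given by a unit vector $f\in L_2(\mathbb R)$ is normal and u.c.p., and it sends the canonical copy of $x\in M_0$ to $\int|f(t)|^2\alpha_{-t}(x)dt$. Let $f$ concentrate at $0$ and compress by $z$. We obtain normal u.c.p.\ maps $M\overline\ot B(\ell_2)\to N$ that send certain contractions weak$^*$ close to the $u_i$. By Kaplansky's theorem we may take these contractions to be images of contractions $a_i\in M_m(A)$. This defines $\Psi$.

A contraction that is weak$^*$ close to a unitary is close to it in $L_2(\tau)$. Hence the positive matrix $[\Psi(a_i^*a_{i'})-\Psi(a_i)^*\Psi(a_{i'})]$ has small trace, and its entries are small in $L_1(\tau)$. The same applies to the $a_i^*$, and (ii) follows.
\end{proof}

\begin{lem}\label{couple}
Let $u_1,\dots,u_k$ be unitaries in $(N,\tau)$ and let $R=2\|\sum u_i\ot\overline{u_i}\|_{\min}$. Let $0<\delta\le1/4$ and $c=\delta/\sqrt R$. There is a c.p.\ map $\Phi:N\to L(\F_k)$ with $\|\Phi\|\le1+4\delta$ and
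\begin{equation}\label{e1}
\widehat{\Phi(x)}(w)=c^{|w|}\,\tau\big(x\,w(u)^*\big)\qquad(x\in N,\ w\in\F_k).
\end{equation}
\end{lem}
\begin{proof}
Note that $R\ge2\sqrt k$, so $c<1$. We use two results of Haagerup \cite{Ha0}: the function $c^{|w|}$ is positive definite, and $\|\lambda(f)\|\le(l+1)\|f\|_2$ when $f$ is supported on words of length $l$. By the first, $\theta(w)=c^{|w|}w(u)$ defines a u.c.p.\ map $\theta:C^*(\F_k)\to N$.

Let $T=\sum(u_i\ot\overline{u_i}+u_i^*\ot\overline{u_i^*})$. Expanding $T^l$ over all words, reduced or not, we get
$$\sum\nolimits_{|w|=l}|\tau(w(u))|^2\le(\tau\ot\overline\tau)(T^l)\le R^l .$$
By the second result, the series $h=\sum_l\sum_{|w|=l}\tau(\theta(w)^*)\lambda(w)$ converges in norm, and
$$\|h\|\le\sum\nolimits_{l\ge0}(l+1)\delta^l\le1+4\delta .$$
We have $\tau(\theta(f))=\tau_0(h\lambda(f))$. So for positive $x\in N$ and positive $f\in C^*(\F_k)$,
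$$0\le\tau(x\theta(f))\le\|x\|\,\|h\|\,\tau_0(\lambda(f)).$$
Hence there is a linear map $\Phi:N\to L(\F_k)$ with $\tau_0(\Phi(x)\lambda(f))=\tau(x\theta(f))$. It satisfies \eqref{e1} and $\Phi(1)=h$. It is c.p.\ because $\theta$ is c.p.\ and
\[\sum\nolimits_{a,b}\tau_0\big(\lambda(f_a)^*\Phi(x_a^*x_b)\lambda(f_b)\big)=\tau\Big(\sum\nolimits_{a,b}x_b\,\theta(f_bf_a^*)\,x_a^*\Big)\ge0.\qedhere\]
\end{proof}

\begin{thm}\label{dich}
Let $A$ be non-nuclear with the LLP. For every f.d.\ $E\subset\C$ and $\vp>0$ there are $d$ and a unital homomorphism $\pi:\C\to M_d(A)$, injective on $E$, such that $\|(\pi_{|E})^{-1}\|_{cb}\le1+\vp$. Thus each of $A\ot\K$ and $\C$ locally embeds in the other.
\end{thm}
\begin{proof}
Let $\C\subset B(H)$. Fix $n$ and $0<\delta\le1/4$. Apply Lemma \ref{gap} with $\eta=\delta^3/n$, and then Lemma \ref{couple}. Split $\{1,\dots,k\}$ into sets $I_1,\dots,I_n$ of size $l=k/n$. Then
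\begin{equation}\label{e2}
c^2l=\delta^2k/(nR)\ge1/\delta .
\end{equation}

\emph{Passing to $C^*(\F_k)$.} Take $a_i$ and $\Psi$ as in Lemma \ref{gap}(ii), with accuracy $\delta c^2/2$. Let $S$ be the operator system spanned by the $a_i$, $a_i^*a_{i'}$ and $a_ia_{i'}^*$. Regard $L(\F_k)$ as a direct summand of $C^*(\F_k)^{**}$, and apply Lemma \ref{weak} to $\Phi\Psi$. By \eqref{e1} we get a c.p.\ map $\phi:S\to C^*(\F_k)$, of norm at most $1+4\delta$, such that for all $i$ and all $i'\ne i$ the three numbers
\begin{equation}\label{e3}
\widehat{\phi(a_i)}(g_i)-c,\qquad
\widehat{\phi(a_i^*a_{i'})}(g_i^{-1}g_{i'})-c^2,\qquad
\widehat{\phi(a_ia_{i'}^*)}(g_ig_{i'}^{-1})-c^2
\end{equation}
have modulus less than $\delta c^2$.

\emph{Reading coefficients in a finite quotient.} Let $w\mapsto U_w$ be the group homomorphism that sends $g_i$ to $U_j$ for $i\in I_j$. Let $Q$ be a finite quotient of $\F_k$, with regular representation $\lambda_Q:\F_k\to M_Q=B(\ell_2(Q))$. Put $\Omega=|Q|^{-1/2}\sum_q e_q\ot e_q$. The formula
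$$\Gamma_Q(w\ot b)=\langle(\lambda_Q(w)\ot b)\Omega,\Omega\rangle\,U_w$$
defines a u.c.p.\ map $\Gamma_Q:C^*(\F_k)\ot M_Q\to\C$, since it is a homomorphism followed by a slice map. The element $\Gamma_Q(w'\ot\lambda_Q(w))$ equals $U_{w'}$ if $w'=w$ in $Q$, and equals $0$ otherwise. As $\F_k$ is residually finite, along the net of finite quotients we have
$$\|\Gamma_Q(x\ot\lambda_Q(w))-\widehat x(w)U_w\|\to0$$
for finitely supported $x$, and so for all $x\in C^*(\F_k)$. Fix $Q$ so that this error is less than $\delta c^2$ for the pairs $(x,w)$ occurring in \eqref{e3}. Extend $\Gamma_Q(\phi\ot Id)$ to a c.p.\ map $\chi:M_m(A)\ot M_Q\to B(H)$ with $\|\chi\|\le1+4\delta$. Write $\chi=V^*\rho(\cdot)V$ with $\rho$ a unital representation.

\emph{Averaging.} Fix $j$ and put
$$y=\frac1{cl}\sum\nolimits_{i\in I_j}a_i\ot\lambda_Q(g_i).$$
Then $\|\chi(y)-U_j\|\le2\delta$. In the expansion of $c^2l^2\chi(y^*y)$, each term with $i\ne i'$ is within $2\delta c^2$ of $c^21$, and each diagonal term has norm at most $2$. So \eqref{e2} gives $\chi(y^*y)\le1+4\delta$. In the same way $\chi(yy^*)\le1+4\delta$. Therefore
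$$|\rho(y)V-VU_j|^2=\chi(y^*y)-\chi(y)^*U_j-U_j^*\chi(y)+U_j^*\chi(1)U_j\le12\delta ,$$
and likewise for $y^*$ and $U_j^*$. Put
$$Y=\begin{pmatrix}0&y\\y^*&0\end{pmatrix},\qquad J=\begin{pmatrix}0&U_j\\U_j^*&0\end{pmatrix},\qquad\gamma=\sqrt{12\delta}.$$
With $\rho$ and $V$ amplified to $2\times2$ matrices, we have shown that $\|\rho(Y)V-VJ\|\le\gamma$.

\emph{Truncating.} The norm of $y$ may be large. Let $f(t)=\max(-1,\min(t,1))$, and let $P_\pm$ be the spectral projections of the symmetry $J$. Since $|f(t)\mp1|\le|t\mp1|$,
$$\|(\rho(f(Y))\mp1)VP_\pm\|\le\|(\rho(Y)\mp1)VP_\pm\|\le\gamma .$$
As $f$ is odd, $f(Y)$ is off-diagonal. Its upper right entry is a contraction $z_j$ with $\|\rho(z_j)V-VU_j\|\le2\gamma$. Comparing with $y$, we see that $\chi(z_j)-U_j$ and $\chi(1)-1$ are $O(\sqrt\delta)$, with absolute constants.

Put $d=2m|Q|$, and let $v_j\in M_d(A)$ be a unitary $2\times2$ matrix with upper left entry $z_j$. Let $\chi'$ be $\chi$ applied to the upper left entry, and write $\chi'=V'^*\rho'(\cdot)V'$. Expanding the square as above gives $\|\rho'(v_j)V'-V'U_j\|=O(\sqrt\delta)$. Since $v_j$ and $U_j$ are unitary, the same holds for their inverses. So for every word $w$ in $n$ letters,
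$$\|\chi'(w(v))-w(U)\|=O((|w|+1)\sqrt\delta).$$

Define $\pi(U_j)=v_j$ for $j\le n$, and $\pi(U_j)=1$ otherwise. Given $E$, approximate a basis of $E$ by polynomials in the $U_j$. Choose first $n$ large and then $\delta$ small. Then $\chi'\pi_{|E}$ is as close as we wish to the inclusion of $E$ in cb-norm. As $\|\chi'\|_{cb}\le1+4\delta$, the theorem follows.
\end{proof}

\section{Approximately inner maps}\label{sinner}

\begin{lem}\label{inner}
Let $A$ be cp-inner.
\begin{itemize}
\item[\rm(i)] $A$ is simple and purely infinite. In particular $M_d(A)$ is isomorphic to a corner of $A$.
\item[\rm(ii)] Every c.c.p.\ map $M_d(A)\to M_d(A)$ is a pointwise limit of compressions of the identity.
\item[\rm(iii)] $A'\cap A_\infty$ contains two isometries with orthogonal ranges, and $A\cong A\ot\OO_\infty$.
\end{itemize}
\end{lem}
\begin{proof}
(i) If $x\ge0$ has norm one, apply the definition to a state taking the value $1$ at $x$. We get $s$ with $s^*xs$ invertible.

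(ii) By (i) we may assume $d=1$. Let $\omega$ be a state. If $\psi$ is c.c.p.\ and $a=\psi(1)+\vp$, then $\psi+\vp\omega=a^{1/2}\alpha(\cdot)a^{1/2}$ with $\alpha$ u.c.p. So $\psi$ is a uniform limit of compressions of u.c.p.\ maps.

(iii) Let $t_1,t_2\in A$ be isometries with orthogonal ranges. There is an isometry $s\in A_\infty$ with
$$s^*xs=t_1xt_1^*+t_2xt_2^*+\omega(x)(1-t_1t_1^*-t_2t_2^*)\qquad(x\in A).$$
The elements $v_i=st_i$ satisfy $v_i^*xv_j=\delta_{ij}x$, and therefore $|xv_i-v_ix|^2=0$. So $\OO_\infty$ embeds unitally in $A'\cap A_\infty$, which implies $A\cong A\ot\OO_\infty$ \cite[\S7.2]{Ro}.
\end{proof}

\begin{dfn}
Let $B$ be separable, possibly without unit. A sequence of c.c.p.\ maps $\theta_n:B\to A$ is \emph{dominant} if for every finite $X\subset B$ and $\vp>0$ the following holds for all large $n$: every c.c.p.\ map $B\to A$ is within $\vp$ on $X$ of a compression of $\theta_n$. A single map is dominant if the constant sequence is.
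\end{dfn}

Equivalently, every map $B\to A_\infty$ induced by a sequence of c.c.p.\ maps is a compression of the map $\theta:B\to A_\infty$ induced by $(\theta_n)$. We then call $\theta$ dominant too. A dominant homomorphism is injective, since all states are limits of its compressions.

\begin{pro}\label{dom}
Let $A$ be a P-algebra.
\begin{itemize}
\item[\rm(i)] Every injective homomorphism $B\to A$ is dominant.
\item[\rm(ii)] If $B$ locally embeds in $\C$, there is a dominant sequence of u.c.p.\ maps $B\to A$.
\end{itemize}
\end{pro}
\begin{proof}
By Corollary \ref{corner} and Lemma \ref{inner}(ii), every complete contraction from a f.d.\ subspace of $A$ into $A$ is a limit of maps $x\mapsto a^*xb$, with $a,b\in A$ contractions.

Let $A\subset B(H)$ and let $S\subset B$ be a f.d.\ operator system. Suppose that $\theta=V^*\rho(\cdot)V$ and $u=V^*\rho(\cdot)W$ take values in $A$, where $\rho$ is a unital representation of $B$ and $V,W$ are contractions. Suppose also that $\|(u_{|S})^{-1}\|_{cb}\le1+\delta$. Let $\psi:B\to A$ be u.c.p. The first paragraph, applied to $(1+\delta)^{-1}\psi(u_{|S})^{-1}$, gives contractions $a,b$ with
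$$\|a^*u(x)b-\psi(x)\|\le2\delta\|x\|\qquad(x\in S).$$
Taking $x=1$ we find $\|Va-Wb\|^2\le4\delta$. Hence
\begin{equation}\label{e4}
\|a^*\theta(x)a-\psi(x)\|\le(2\delta+2\sqrt\delta)\|x\|\qquad(x\in S).
\end{equation}
As in Lemma \ref{inner}(ii), it is enough to test dominance on u.c.p.\ maps $\psi$. So (i) follows by taking both $u$ and $\theta$ to be the given homomorphism.

For (ii), Theorem \ref{dich} and Lemma \ref{inner}(i) give a complete contraction $S\to A$ whose inverse has cb-norm less than $1+\delta$. By Corollary \ref{corner} we may assume that it has the form $u(x)=\phi(x\ot e_{12})_{12}$ with $\phi:M_2(B)\to M_2(A)$ u.c.p. Put $\theta(x)=\phi(x\ot1)_{11}$. This map is u.c.p., and the Stinespring dilation of $\phi$ puts $\theta$ and $u$ in the form above. Now let $S$ increase and $\delta\to0$ in \eqref{e4}.
\end{proof}

For two homomorphisms $\phi,\psi$ from $B$ to matrix algebras over a $C^*$-algebra, write $\phi\sim\psi$ if there is $v$ with $v^*v=\phi(1)$ and $v\phi(\cdot)v^*=\psi$. For unital homomorphisms into $A$, the relation $\phi\sim\psi$ over $A_\infty$ means approximate unitary equivalence. The next lemma is the usual $2\times2$ matrix argument, as in \cite{Ga1,Ga2}.

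\begin{lem}\label{two}
Let $D$ be unital, and let $\phi,\psi:B\to D_\infty$ be homomorphisms with $\psi=c^*\phi(\cdot)c$ and $\|c\|\le1$.
\begin{itemize}
\item[\rm(i)] We have $\phi(x)c=c\psi(x)$ and $c^*c\psi(x)=\psi(x)$. Here $B$ need not be unital.
\item[\rm(ii)] If $\phi$ is also a compression of $\psi$, then $\phi\ot1\sim\psi\ot1$ over $(D\ot\OO_2)_\infty$.
\item[\rm(iii)] If $D$ is cp-inner, $\phi$ and $\psi$ take values in $D$, and $\psi$ extends to a homomorphism $B\ot\OO_2\to D$, then $\phi\oplus\psi\sim\phi$ over $D_\infty$.
\end{itemize}
\end{lem}
\begin{proof}
For (i), note that $0\le|\phi(x)c-c\psi(x)|^2=\psi(x)^*(c^*c-1)\psi(x)\le0$.

Let $p=\phi(1)\oplus0$ and $q=0\oplus\psi(1)$. Let $\mathcal R$ be the commutant of $(\phi\oplus\psi)(B)$ in $(p+q)M_2(D_\infty)(p+q)$. By (i), $c\psi(1)\ot e_{12}$ lies in $\mathcal R$ and shows that $q\precsim p$ there. So $p$ is full in $\mathcal R$. We use Cuntz's theorem that two full, properly infinite projections with the same $K_0$-class are equivalent \cite[\S4.1]{Ro}.

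In (ii), $q$ is also full, and the theorem applies to $p\ot1$ and $q\ot1$ in $\mathcal R\ot\OO_2$. In (iii), $p$ and $p+q$ are properly infinite in $\mathcal R$ by Lemma \ref{inner}(iii). Moreover $[q]=0$, because $q\mathcal Rq$ contains $\OO_2$ unitally. So $p$ is equivalent to $p+q$. In both cases the partial isometry implements the asserted equivalence.
\end{proof}

\section{The cone algebra}\label{scone}

In this section $A$ is cp-inner, and $\theta_n:B\to A$ is a dominant sequence of u.c.p.\ maps. We make it multiplicative in three steps. As in \cite{Pi}, the first step takes place on the cone $C_0(B)=C_0((0,1],B)$.

\begin{lem}\label{cone}
There is a dominant homomorphism $\sigma:C_0(B)\to A_\infty$.
\end{lem}
\begin{proof}
By the Kasparov--Stinespring theorem, $\theta_n$ is the $(1,1)$ entry of a homomorphism $\pi_n:B\to M(A\ot\K)$. For $1\le l\le n$, let $h_{n,l}$ be the piecewise linear function on $[0,1]$ that equals $1$ at $l/n$ and $0$ at the other multiples of $1/n$. Let $(x_i)$ be dense in $B$.

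Choose $e_n$ in the convex hull of the projections $1\ot(e_{11}+\dots+e_{rr})$, $r\ge1$, and put $d_{k,l}=h_{n,l}(ke_n/n)^{1/2}$ for $k,l\le n$. Since this convex hull contains a quasicentral approximate unit, we can arrange that $\|[d_{k,l},\pi_n(x_i)]\|\le n^{-2}$ for $i\le n$. Define
$$\sigma_n(F)=\bigoplus_{k=1}^n\ \sum_{l=1}^nd_{k,l}\,\pi_n(F(l/n))\,d_{k,l}.$$
This is a c.c.p.\ map into a matrix algebra over $A$, which we regard as a corner of $A$. We have
$$\sigma_n(f\ot x)=\bigoplus\nolimits_kf(ke_n/n)\pi_n(x)+o(1),$$
and the two factors commute asymptotically. So the induced map $\sigma$ is a homomorphism. Taking $(1,1)$ entries in each block gives isometries $w_1,\dots,w_n\in A$, with orthogonal ranges, such that
$$w_k^*\sigma_n(F)w_{k'}=\delta_{kk'}\theta_n(F(k/n)).$$

Let $X\subset C_0(B)$ be finite. Fix $r$ so that each $F\in X$ is close to $\sum_lh_{r,l}\ot F(l/r)$. Let $\psi:C_0(B)\to A$ be c.c.p. For $n$ large, independently of $\psi$, there are $c_1,\dots,c_r$ such that $c_l^*\theta_n(x)c_l$ is as close as we like to $\psi(h_{r,l}\ot x)$, for $x=1$ and for $x=F(l/r)$ with $F\in X$. Put $c=\sum_lw_{\lfloor ln/r\rfloor}c_l$. Then $c^*c$ is close to $\psi(\sum_l h_{r,l}\ot1)\le1$, and $c^*\sigma_n(F)c$ is close to $\psi(F)$ for $F\in X$. A slight rescaling makes $c$ a contraction.
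\end{proof}

To remove the cone we use the projection that Blackadar and Cuntz \cite{BC} attach to a scaling element.

\begin{lem}\label{scale}
There is a dominant homomorphism $B\to A_\infty$.
\end{lem}
\begin{proof}
Let $b$ be the tent function supported in $[3/4,1]$ with $b(7/8)=1$. Let $\beta$ be the endomorphism $F\mapsto F\circ b$ of $C_0(B)$. The c.c.p.\ maps given by $\gamma_r(F)(t)=\min(rt,1)F(3/4+t/8)$ satisfy $\gamma_r\beta\to Id$. So $\sigma\beta$ is dominant, and $\sigma$ is a compression of it. By Lemma \ref{two}(i) there is a contraction $c\in A_\infty$ with
$$\sigma(F\circ b)c=c\sigma(F),\qquad c^*c\sigma(F)=\sigma(F).$$

Choose $g,g',h\in C_0((0,1])$ with values in $[0,1]$ as follows. The function $g$ is $0$ on $(0,1/4]$ and $1$ on $[1/2,1]$. The function $g'$ is $1$ on $[1/4,1]$. The function $h$ is supported in $[1/2,3/4]$ and has $h(5/8)=1$. Write $\widetilde f=\sigma(f\ot1)$, and put
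$$y=c\,\widetilde g^{\,1/2}=\widetilde{g\circ b}^{\,1/2}c .$$
Then $y^*y=\widetilde g$ and $(1-\widetilde g)y=0$. So $w=y+(1-\widetilde g)^{1/2}$ is an isometry, and
$$p=1-ww^*=\widetilde g-yy^*-y(1-\widetilde g)^{1/2}-(1-\widetilde g)^{1/2}y^*$$
is a projection. This formula shows that $\widetilde{g'}p=p$.

Let $\rho(x)=\sigma(g'\ot x)$ for $x\in B$. It commutes with $\widetilde g$, and
$$\rho(x)y=\sigma((g\circ b)^{1/2}\ot x)c=c\,\sigma(g^{1/2}\ot x)=y\rho(x).$$
So the s.a.\ set $\rho(B)$ commutes with $p$. Since $\rho(x)\rho(x')=\widetilde{g'}\rho(xx')$, the map $x\mapsto p\rho(x)p$ is a homomorphism. It is induced by a sequence of c.c.p.\ maps, because $\sigma$ is.

Finally $\widetilde hw=0$, so $\widetilde hp\rho(x)p\widetilde h=\sigma(h^2\ot x)$. If $\psi:B\to A_\infty$ is induced by c.c.p.\ maps, then $F\mapsto\psi(F(5/8))$ is a compression of $\sigma$. Taking $F=h^2\ot x$ shows that $\psi$ is a compression of $p\rho(\cdot)p$.
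\end{proof}

\begin{pro}\label{theta}
There is a dominant homomorphism $\theta:B\to A$, with $\theta(1)\ne1$, that extends to a homomorphism $B\ot\OO_2\to A$.
\end{pro}
\begin{proof}
Let $(\phi_n)$ be a sequence of c.c.p.\ maps inducing the homomorphism of Lemma \ref{scale}. There are non-zero projections $p_n$ with $\|\phi_n(1)-p_n\|\to0$. The algebra $D=A\ot\OO_2$ is simple and purely infinite with $K_0(D)=0$, so it contains isometries $v_n$ with $v_nv_n^*=p_n\ot1$. Put $\psi_n=v_n^*(\phi_n(\cdot)\ot1)v_n$.

By dominance, any two subsequences of $(\psi_n)$ induce unital homomorphisms $B\to D_\infty$ that are compressions of each other. Lemma \ref{two}(ii) then shows the following. For each finite $X$ and $\vp>0$, and all large $n,n'$, the maps $\psi_n\ot1$ and $\psi_{n'}\ot1$ are unitarily conjugate in $D\ot\OO_2$ up to $\vp$ on $X$. So suitable unitary conjugates of a subsequence converge pointwise to a homomorphism $\psi:B\to A\ot\OO_2\ot\OO_2$.

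Embed $\OO_2^{\ot3}\cong\OO_2$ in $\OO_\infty$, with unit $e\ne1$. Let $\theta$ be the restriction to $B$ of
$$\psi\ot Id:B\ot\OO_2\to A\ot\OO_2^{\ot3}\subset A\ot\OO_\infty\cong A .$$
Along the subsequence, $\phi_n\ot e$ is asymptotically a compression of $\theta$. We recover $\phi_n$ from $\phi_n\ot e$ by a slice map $A\cong A\ot\OO_\infty\to A$, and this map is approximately inner. Hence $\theta$ is dominant.
\end{proof}

\section{Main results}\label{smain}

Let $I=A\ot\K$. Each element of $KK(B,A)=KK(B,I)$ is given by a Cuntz pair, that is, by two homomorphisms $B\to M(I)$ that agree modulo $I$. We quote two theorems.

\medskip\noindent\emph{Absorption} (Thomsen \cite[\S2]{Th}). Let $\pi:B\to M(I)$ be a homomorphism, and let $\pi^+$ be its unital extension to $B^+=B\oplus\CC$. Assume that every c.c.p.\ map $B^+\to I$ is a pointwise limit of maps $W_n^*\pi^+(\cdot)W_n$, where $W_n\in M(I)$ and $W_n^*k\to0$ for all $k\in I$. Then $\pi$ is \emph{absorbing}: for every homomorphism $\rho:B\to M(I)$ there are unitary conjugates of $\rho\oplus\pi$ that agree with $\pi$ modulo $I$ and tend to $\pi$ pointwise.

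\medskip\noindent\emph{Stable uniqueness} (Dadarlat and Eilers \cite[Th.~3.8]{DE}). If a Cuntz pair $(\phi,\psi)$ has class $0$, there are a homomorphism $\rho:B\to M(I)$ and unitaries $u_n\in M_2(I)+\CC1$ with $u_n(\phi\oplus\rho)(\cdot)u_n^*\to\psi\oplus\rho$ pointwise.

\medskip
In the second statement $\rho$ may be replaced by any absorbing $\pi$. To see this, add $\pi$ and conjugate $\rho\oplus\pi$ close to $\pi$.

\begin{thm}\label{maps}
Let $A$ be cp-inner, and assume that there is a dominant sequence of u.c.p.\ maps $B\to A$.
\begin{itemize}
\item[\rm(i)] Every $\kappa\in KK(B,A)$ is the class of a dominant homomorphism. It can be chosen unital if $\kappa_*[1]=[1]$.
\item[\rm(ii)] Two unital dominant homomorphisms with the same class are approximately unitarily equivalent.
\end{itemize}
\end{thm}
\begin{proof}
Let $\theta$ be given by Proposition \ref{theta}. Put $f=\theta(1)$ and $\pi=\theta\ot1:B\to M(I)$.

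We first check that $\pi$ is absorbing. It suffices to treat c.c.p.\ maps $B^+\to M_d(A)$. Such a map has the form $t^*\phi(\cdot)t$, where $t$ is a row of $d$ isometries with orthogonal ranges and $\phi:B\oplus\CC\to A$ is c.c.p. Choose contractions $c_n$ with $c_n^*\theta(x)c_n\to\phi(x,0)$, and an isometry $v$ with $vv^*\le1-f$. Let $W_n$ have $n$-th row $(fc_n+v\phi(0,1)^{1/2})t$ and all other rows zero. These $W_n$ satisfy Thomsen's condition.

There are isometries $s_1,s_2,\dots\in A$ with orthogonal ranges that commute with $\theta(B)$. Indeed, add such a sequence in the given unital copy of $\OO_2$ in $fAf$ to such a sequence in $(1-f)A(1-f)$. Define $\iota:I\to A$ by $\iota(a\ot e_{ij})=s_ias_j^*$. It induces the usual identification of $KK(B,I)$ with $KK(B,A)$, and $\iota(\pi(x)k)=\theta(x)\iota(k)$. Since $\pi(B)\cap I=0$, we get a homomorphism
$$\Lambda:\pi(B)+I\to A,\qquad\Lambda(\pi(x)+k)=\theta(x)+\iota(k).$$

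(i) By absorption, $\kappa$ is given by a Cuntz pair $(\rho_0,\rho_1)$ with values in $\pi(B)+I$. The image of $\kappa$ in $KK(B,\pi(B)+I)$ is $[\rho_0]-[\rho_1]$. Applying $\Lambda$ gives $\kappa=[\Lambda\rho_0]-[\Lambda\rho_1]$.

The classes of homomorphisms $B\to A$ are closed under addition, because $M_2(A)$ is a corner of $A$. They are closed under negation, because $A\cong A\ot\OO_\infty$ and $\OO_\infty$ has an endomorphism of class $-1$. So $\kappa$ is the class of a homomorphism. Adding $\theta$, whose class is $0$, makes it dominant. If $\kappa_*[1]=[1]$, the image of the unit is equivalent to $1$, and we conjugate by an isometry.

(ii) Let $[\phi]=[\psi]$. Apply stable uniqueness to the pair $(\phi\ot e_{11},\psi\ot e_{11})$ with $\rho=\pi$. Then apply the unital extension of $\Lambda$ to the entries. This gives $\phi\oplus\theta\sim\psi\oplus\theta$ over $A_\infty$. Since $\phi$ and $\psi$ are dominant, Lemma \ref{two}(iii) gives $\phi\sim\psi$.
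\end{proof}

\begin{thm}\label{emb}
Let $A$ be a P-algebra. A separable unital $C^*$-algebra $B$ embeds in $A$ if and only if it locally embeds in $\C$. In that case every $\kappa\in KK(B,A)$ is the class of an embedding, which can be chosen unital if $\kappa_*[1]=[1]$. Two unital embeddings with the same class are approximately unitarily equivalent.
\end{thm}
\begin{proof}
The condition is necessary because $A$ has the LLP. The rest follows from Proposition \ref{dom} and Theorem \ref{maps}.
\end{proof}

We call $A$ and $B$ \emph{unitally $KK$-equivalent} if some invertible $\kappa\in KK(B,A)$ satisfies $\kappa_*[1]=[1]$.

\begin{thm}\label{iso}
Two P-algebras are isomorphic if and only if they are unitally $KK$-equivalent.
\end{thm}
\begin{proof}
By Theorem \ref{emb}, $\kappa$ and $\kappa^{-1}$ are the classes of unital embeddings $\phi:B\to A$ and $\psi:A\to B$. By the same theorem, $\psi\phi$ and $\phi\psi$ are approximately unitarily equivalent to the identity maps. Elliott's intertwining argument \cite[Cor.~2.3.4]{Ro} gives $A\cong B$.
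\end{proof}

\section{Construction of the examples}

Let $A_P$ be a separable unital non-nuclear algebra with the WEP and the LLP, as provided by \cite{Pi}.

\begin{thm}\label{range}
Every separable unital $A_0$ with the WEP and the LLP is unitally $KK$-equivalent to a P-algebra, which is unique up to isomorphism.
\end{thm}
\begin{proof}
If $A_0$ is nuclear, tensor it with the unitization of $C_0(A_P)$. This keeps the WEP, the LLP and the unital homotopy type. So we may assume that $A_0$ is not nuclear.

Given $A_n$, let $(\alpha_k)$ be a pointwise dense sequence of u.c.p.\ maps $A_n\to A_n$ that contains the identity. Let $A_{n+1}$ be the Toeplitz algebra of $\bigoplus_kA_n\ot_{\alpha_k}A_n$. The creation operator of $1\ot1$ in the $k$-th summand is an isometry $s$ with $s^*xs=\alpha_k(x)$ for $x\in A_n$.

Let $A$ be the closure of $\bigcup A_n$. It has the WEP and the LLP by Lemma \ref{toep}. The vacuum expectations combine to give conditional expectations $E_n:A\to A_n$, which tend pointwise to the identity. In particular $A$ is not nuclear. If $\alpha:A\to A$ is u.c.p., then on a finite subset of $\bigcup A_n$ it is close to $E_n\alpha_{|A_n}$ for large $n$, and hence to one of the $\alpha_k$. So $A$ is cp-inner.

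The maps $E_n$ also show that the inductive system is admissible in the sense of \cite[\S2.4]{MN}. So the Milnor sequence computes $KK(A,D)$ from the groups $KK(A_n,D)$, for every separable $D$. Each inclusion $A_n\subset A_{n+1}$ is a $KK$-equivalence, so $KK(A,D)\to KK(A_0,D)$ is bijective for all such $D$. Hence $A_0\subset A$ is a $KK$-equivalence. Uniqueness is Theorem \ref{iso}.
\end{proof}

Under the UCT, isomorphisms in $K$-theory lift to $KK$-equivalences, and all invariants are realized by nuclear algebras \cite{Ro}. This gives:

\begin{cor}
The invariant $(K_0(A),[1],K_1(A))$ classifies the P-algebras satisfying the UCT. Its range consists of all triples $(G_0,g,G_1)$ with $G_0,G_1$ countable abelian groups and $g\in G_0$.
\end{cor}

\begin{cor}
There is a separable unital $C^*$-algebra $\mathcal P$, locally embeddable in $\C$, with the following property: every separable unital $C^*$-algebra that locally embeds in $\C$ has a unital embedding in $\mathcal P$, unique up to approximate unitary equivalence. The algebra $\mathcal P$ is unique up to isomorphism. It is simple, has the WEP and the LLP, and contains every separable $C^*$-algebra with the LLP.
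\end{cor}
\begin{proof}
Take the P-algebra that is $KK$-equivalent to $\OO_2$ and apply Theorem \ref{emb}. Uniqueness follows by intertwining, as in Theorem \ref{iso}. For the last assertion, recall that the LLP passes to the unitization.
\end{proof}

\begin{pro}\label{nec}
There is a separable, unital, simple, purely infinite, non-nuclear algebra with the WEP and the LLP that is not cp-inner. By Theorem \ref{range}, such algebras are therefore not classified by $KK$-theory.
\end{pro}
\begin{proof}
Let $A_0=A_P\oplus A_P$. Let $\rho$ be a faithful unital representation of $A_0$ of infinite multiplicity on a separable space $H$. Let $A$ be the Toeplitz algebra of $H\ot A_0$, with left action $\rho\ot1$. It is simple and purely infinite by Kumjian's theorem \cite{Ku}. It has the WEP and the LLP by Lemma \ref{toep}. Let $E_0:A\to A_0$ be the vacuum expectation; its existence shows that $A$ is not nuclear.

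On the complement of the vacuum in the Fock module, $A_0$ acts through $\rho\ot1$. So for each isometry $s\in A$,
$$E_0(s^*xs)=a^*xa+\nu(x)\qquad(x\in A_0),$$
with $a\in A_0$ and $\nu$ a nuclear c.c.p.\ map. Let $\alpha$ exchange the two summands of $A_0$, and suppose that $\alpha E_0$ is approximately inner. Take $x=(y,0)$ and look at the second coordinate, where $a^*xa$ vanishes. We find that the identity of $A_P$ is a limit of nuclear maps, a contradiction.
\end{proof}

\section{A more general viewpoint}

Theorem \ref{maps} uses neither the WEP nor the LLP, and it leads to a classification of all cp-inner algebras. Say that $B$ \emph{approximately factors through} $A$ if there are u.c.p.\ maps $\alpha_n:B\to M_{d_n}(A)$ and $\beta_n:M_{d_n}(A)\to B$ with $\beta_n\alpha_n\to Id_B$ pointwise.

\begin{thm}
Two separable cp-inner $C^*$-algebras are isomorphic if and only if they are unitally $KK$-equivalent and each approximately factors through the other.
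\end{thm}
\begin{proof}
A non-zero corner is a u.c.p.\ retract, so by Lemma \ref{inner}(i) we may take $d_n=1$. A c.c.p.\ map $\psi:B\to A$ is close to $(\psi\beta_n)\alpha_n$ on finite sets, uniformly in $\psi$. Also $\psi\beta_n$ is a limit of compressions of the identity. So $(\alpha_n)$ is dominant, and Theorem \ref{maps} applies in both directions.

By the same argument, a homomorphism with approximate c.c.p.\ left inverses is dominant. Conversely, a dominant homomorphism $B\to A$ has such left inverses, because each $\alpha_n$ is a limit of its compressions. Hence the two composites in the proof of Theorem \ref{iso} are dominant, as are the identity maps, and that proof applies.
\end{proof}

All nuclear algebras approximately factor through each other, so this contains the unital Kirchberg--Phillips theorem. Our last result says that the WEP and the LLP together allow exactly one more factorization type.

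\begin{cor}\label{same}
Let $A$ and $B$ be non-nuclear with the WEP and the LLP. Then each approximately factors through the other. Consequently, for every $C^*$-algebra $D$, the pair $(A,D)$ is nuclear if and only if $(B,D)$ is.
\end{cor}
\begin{proof}
Let $q:\C\to B$ be a quotient map, let $S\subset B$ be a f.d.\ operator system, and let $\ell:S\to\C$ be a u.c.p.\ lifting. Apply Theorem \ref{dich} to $E=\ell(S)$. By Proposition \ref{ext}, the maps $\pi\ell$ and $q(\pi_{|E})^{-1}$ nearly extend to u.c.p.\ maps $\alpha:B\to M_d(A)$ and $\beta:M_d(A)\to B$. Then $\beta\alpha$ is close to the identity on $S$.

If $(A,D)$ is nuclear and $t\in B\ot D$, we have
$$\|(\beta\alpha\ot Id)t\|_{\max}\le\|(\alpha\ot Id)t\|_{\max}=\|(\alpha\ot Id)t\|_{\min}\le\|t\|_{\min}.$$
In the limit this gives $\|t\|_{\max}\le\|t\|_{\min}$.
\end{proof}

\begin{rem}
We do not know whether there is a similar classification in the stably finite case. Nor do we know whether the full $C^*$-algebra of a non-amenable discrete group can have the WEP.
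\end{rem}

\begin{thebibliography}{99}

\bibitem{BC} B. Blackadar and J. Cuntz, The structure of stable algebraically simple $C^*$-algebras, \emph{Amer. J. Math.} {\bf104} (1982), 813--822.

\bibitem{BO} N.P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., Providence, RI, 2008.

\bibitem{Da} M. Dadarlat, Nonnuclear subalgebras of AF algebras, \emph{Amer. J. Math.} {\bf122} (2000), 581--597.

\bibitem{DE} M. Dadarlat and S. Eilers, Asymptotic unitary equivalence in $KK$-theory, \emph{$K$-Theory} {\bf23} (2001), 305--322.

\bibitem{FW} F. Fournier-Facio and R. Willett, The Local Lifting Property, Property FD, and stability of approximate representations, arXiv:2603.18456.

\bibitem{Ga1} J. Gabe, A new proof of Kirchberg's $\OO_2$-stable classification, \emph{J. reine angew. Math.} {\bf761} (2020), 247--289.

\bibitem{Ga2} J. Gabe, Classification of $\OO_\infty$-stable $C^*$-algebras, \emph{Mem. Amer. Math. Soc.} {\bf293} (2024).

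\bibitem{Ha0} U. Haagerup, An example of a non nuclear $C^*$-algebra which has the metric approximation property, \emph{Invent. Math.} {\bf50} (1979), 279--293.

\bibitem{Ha} U. Haagerup, Injectivity and decomposition of completely bounded maps, Springer Lecture Notes in Math. {\bf1132} (1985), 170--222.

\bibitem{Io} A. Ioana, Failure of the local lifting property for $C^*(\F_2\times\F_2)$, arXiv:2611.36797.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, MIP$^*$=RE, arXiv:2001.04383.

\bibitem{JP} M. Junge and G. Pisier, Bilinear forms on exact operator spaces and $B(H)\ot B(H)$, \emph{Geom. Funct. Anal.} {\bf5} (1995), 329--363.

\bibitem{Kir} E. Kirchberg, On nonsemisplit extensions, tensor products and exactness of group $C^*$-algebras, \emph{Invent. Math.} {\bf112} (1993), 449--489.

\bibitem{KP} E. Kirchberg and N.C. Phillips, Embedding of exact $C^*$-algebras in the Cuntz algebra $\OO_2$, \emph{J. reine angew. Math.} {\bf525} (2000), 17--53.

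\bibitem{Ku} A. Kumjian, On certain Cuntz--Pimsner algebras, \emph{Pacific J. Math.} {\bf217} (2004), 275--289.

\bibitem{MN} R. Meyer and R. Nest, The Baum--Connes conjecture via localisation of categories, \emph{Topology} {\bf45} (2006), 209--259.

\bibitem{Ph} N.C. Phillips, A classification theorem for nuclear purely infinite simple $C^*$-algebras, \emph{Doc. Math.} {\bf5} (2000), 49--114.

\bibitem{Pim} M. Pimsner, A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\mathbb Z$, \emph{Fields Inst. Commun.} {\bf12} (1997), 189--212.

\bibitem{Pi} G. Pisier, A non-nuclear $C^*$-algebra with the Weak Expectation Property and the Local Lifting Property, \emph{Invent. Math.} {\bf222} (2020), 513--544.

\bibitem{PiG} G. Pisier, Operator spaces with the WEP, the OLLP and the Gurarii property, preprint.

\bibitem{PR} G. Pisier and J. Roydor, Operator space theory from the maximal viewpoint, arXiv:2610.21929.

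\bibitem{Ro} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. {\bf126}, Springer, Berlin, 2002, 1--145.

\bibitem{Roy} J. Roydor, On local embeddability into $C^*(\F_\infty)$, arXiv:2611.32364.

\bibitem{Th} K. Thomsen, On absorbing extensions, \emph{Proc. Amer. Math. Soc.} {\bf129} (2001), 1409--1417.

\end{thebibliography}
\end{document}
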